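\documentclass[11pt,a4paper]{article}
\usepackage[utf8]{inputenc}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newcommand{\R}{\mathbb R}
\newcommand{\Z}{\mathbb Z}
\newcommand{\Q}{\mathbb Q}
\newcommand{\Act}{\mathcal A}
\newcommand{\htop}{h_{top}}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator{\rk}{rk}

\title{Filtered contact homology and topological entropy}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Alves proved that if the cylindrical contact homology of a hypertight contact form is non-zero in exponentially many free homotopy classes, then all Reeb flows on the contact manifold have positive topological entropy. For smooth Reeb flows we remove both the homotopy classes and the hypertightness from this theorem. In every dimension, the same entropy bound follows from exponential growth of the rank of cylindrical contact homology, or of contact homology linearised at any augmentation. We deduce this from an inequality for cylindrical contact homology in short action windows, which holds on every closed contact manifold and is an equality in dimension three. As an application we construct non-fillable contact manifolds with nilpotent fundamental group on which every smooth Reeb flow has positive entropy.
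\end{abstract}

\section{Introduction}

This paper compares the size of contact homology with the topological entropy of Reeb flows. In \cite{A} Alves bounded the entropy from below by counting the free homotopy classes in which cylindrical contact homology does not vanish. We show that for smooth flows one may use the rank of the homology instead, that hypertightness is not needed, and that in dimension three a filtered version of the rank gives the entropy exactly.

\subsection{Notation and earlier work}

Throughout, $(M,\xi)$ is a closed co-oriented contact manifold of dimension $2n+1\geq3$. Contact forms define $\xi$ and are of class $C^\infty$ unless we say otherwise, and they converge in the $C^\infty$ topology. We write $R_\lambda$ for the Reeb vector field of $\lambda$ and $\htop(\lambda)$ for the topological entropy of its flow. The number of closed orbits of period at most $T$, multiple covers included, is $P_\lambda(T)$. A form is \emph{hypertight} if none of its closed orbits is contractible.

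The main theorem of \cite{A} is the following. Let $\lambda_0$ be hypertight. Let $N(T)$ count the free homotopy classes with non-zero cylindrical contact homology in which all orbits of $\lambda_0$ are simple, non-degenerate and of period less than $T$. If $N(T)\geq e^{aT+b}$ for large $T$, then every $C^2$ contact form $\lambda=f\lambda_0$ satisfies
\begin{equation}\label{alves}
\htop(\lambda)\geq \frac{a}{\max f}.
\end{equation}
Homotopy classes are counted because the number of closed orbits does not bound the entropy from below \cite{Kal}. As a result the theorem is empty unless $\pi_1(M)$ grows exponentially.

Bounds in terms of ranks are known for other theories. Beginning with Macarini and Schlenk \cite{MS}, the growth of invariants of Legendrian submanifolds has been converted into volume growth \cite{A1,AM}. For closed orbits, the strongest results we know concern the barcode entropy of \c{C}ineli, Ginzburg and G\"urel \cite{CGG}. If $M$ bounds a Liouville domain, the barcode entropy of symplectic homology is at most $\htop(\lambda)$, by Fender, Lee and Sohn \cite{FLS}. Equality holds in dimension three, by \c{C}ineli, Ginzburg, G\"urel and Mazzucchelli \cite{CGGM}. Ahn \cite{Ahn} treats relative symplectic cohomology. These results on closed orbits all need a filling. They also use perturbations that break the circle symmetry of the action functional, and such perturbations are not available in contact homology. In dimension three, positivity of the entropy is now known under purely topological hypotheses \cite{CE,GHS}.

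\subsection{Statement of results}

We start with a dynamical tool. It says that closed orbits in excess of the entropy can be removed by a very small perturbation.

\begin{theorem}\label{T1}
Let $\lambda$ be a contact form on $(M,\xi)$. For large integers $T$ there are non-degenerate forms $\lambda_T=e^{g_T}\lambda$ with $\|g_T\|_{C^2}=O(T^{-2})$ and
\[
P_{\lambda_T}(T)\leq e^{(\htop(\lambda)+o(1))T}.
\]
\end{theorem}

The proof combines the B\'ezout argument of Artin and Mazur \cite{ArM}, Yomdin's reparametrisation lemma \cite{Y2}, and a quantitative Kupka--Smale argument in the manner of Yomdin \cite{Y1} and of Kaloshin and Hunt \cite{KH}. A bound of the same kind for vector fields appears in \cite{AMV}, also based on Yomdin's theory and on a system of equations with one block for each orbit segment. We need perturbations through contact forms, of controlled size, and we give a complete proof.

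Next we define the growth rates; details are in Section~\ref{S3}. Let $\lambda_0$ be hypertight and $S>0$. Non-degenerate forms $\lambda_0'$ close to $\lambda_0$ have cylindrical contact homology groups $CH^{\leq T}(\lambda_0')$ for all $T\leq S$. Put
\[
\rk(T)=\inf_{S\geq T}\ \limsup_{\lambda_0'\to\lambda_0}\ \rank\big(CH^{\leq T}(\lambda_0')\to CH^{\leq S}(\lambda_0')\big),
\qquad
\Gamma(\lambda_0)=\limsup_{T\to\infty}\frac{\log^+\rk(T)}{T}.
\]
A class counted by $N(T)$ contains finitely many orbits, all simple and non-degenerate, and its complex persists under small perturbations. Hence $\rk(T)\geq N(T)$ and $\Gamma(\lambda_0)\geq a$.

If $\lambda_0$ is any non-degenerate form and $e_0$ is an augmentation of its contact homology algebra, we use linearised contact homology and put
\[
\Gamma(\lambda_0,e_0)=\limsup_{T\to\infty}\frac1T\log^+\rank\big(LCH^{\leq T}_{e_0}(\lambda_0)\to LCH_{e_0}(\lambda_0)\big).
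\]

Finally, cylindrical contact homology $CH^I$ is defined for \emph{every} non-degenerate form if the action window $I$ is shorter than the least period. So for any contact form $\lambda$ and small $\epsilon>0$ we can set
\[
b_\epsilon(\lambda,t)=\limsup_{\lambda'\to\lambda}\ \rank\big(CH^{(t-2\epsilon,\,t+\epsilon]}(\lambda')\to CH^{(t-\epsilon,\,t+2\epsilon]}(\lambda')\big),
\]
\[
\hbar_\epsilon(\lambda)=\limsup_{t\to\infty}\frac{\log^+b_\epsilon(\lambda,t)}{t},
\qquad
\hbar(\lambda)=\limsup_{\epsilon\to0}\hbar_\epsilon(\lambda).
\]
Upper limits over forms run over non-degenerate forms and all auxiliary choices. The number $\hbar(\lambda)$ is modelled on barcode entropy. It needs neither a filling nor an augmentation, and it makes sense on overtwisted manifolds. Our main result is the following.

\begin{theorem}\label{T2}
Every contact form $\lambda$ on a closed contact manifold satisfies $\htop(\lambda)\geq\hbar(\lambda)$. Suppose moreover that $\lambda=f\lambda_0$, where either
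\begin{itemize}
\item[(a)] $\lambda_0$ is hypertight and $\Gamma=\Gamma(\lambda_0)$, or
\item[(b)] $\lambda_0$ is non-degenerate, $e_0$ is any augmentation, and $\Gamma=\Gamma(\lambda_0,e_0)$.
\end{itemize}
Then
\[
\htop(\lambda)\ \geq\ \hbar(\lambda)\ \geq\ \frac{\Gamma}{\max f}.
\]
\end{theorem}

For smooth forms this contains \eqref{alves}. Unlike \eqref{alves}, it does not cover forms of class $C^2$; see Section~\ref{S7}. In dimension three the first inequality loses nothing, whether or not the manifold is fillable or tight.

\begin{theorem}\label{T3}
Every contact form $\lambda$ on a closed $3$-manifold satisfies $\htop(\lambda)=\hbar(\lambda)$.
\end{theorem}

The last theorem gives manifolds to which neither \eqref{alves} nor the results on symplectic homology apply. They are also examples for the first part of \cite[Question 3]{A}.

\begin{theorem}\label{T4}
In every odd dimension at least $7$ there is a closed connected contact manifold which has nilpotent fundamental group, has no strong symplectic filling, and on which every smooth Reeb flow has positive topological entropy.
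\end{theorem}

\textbf{Plan of the paper.} Section~\ref{S2} proves Theorem~\ref{T1}. Section~\ref{S3} sets up contact homology. Theorems~\ref{T2}, \ref{T3} and \ref{T4} are proved in Sections~\ref{S4}, \ref{S5} and \ref{S6}. Section~\ref{S7} describes what we have not settled.

\textbf{Remark.} We must allow multiply covered orbits, so we use Pardon's construction of contact homology \cite{P}. The properties we need are listed in Section~\ref{S31}.

\section{Closed orbits of nearby flows and topological entropy}\label{S2}

In this section $h=\htop(\lambda)$ and $T$ is a large integer. The letter $C$ denotes constants independent of $T$, and $E$ denotes quantities of the form $e^{CT}$. Both may change from line to line. We embed $M$ in some $\R^q$ as a real analytic submanifold and fix a finite analytic atlas.

Call a family $u_T$ of smooth maps or tensors \emph{tame} if $|D^ku_T|\leq(T+k)^{C(k+1)}$ in the charts, for all $k\geq0$. Fixed analytic maps and Gevrey bump functions are tame. A set with $k$ elements has at most $k^k$ partitions. Hence, by the formulas of Leibniz and Fa\`a di Bruno, products, derivatives and compositions of tame families are tame. So are the inverses of bounded tame matrices whose determinants stay away from zero. So, finally, are the inverses of tame embeddings $u$ with such Jacobian matrices: $D^k(u^{-1})\circ u$ is a sum of at most $C^kk!$ products of $k$ derivatives of $(Du)^{-1}$, of total order $k-1$.

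\begin{lemma}\label{Lflow}
Let $Y=Y_T$ be tame vector fields, bounded in $C^1$. For $t\geq0$, the derivatives of order $k\geq1$ of $(t,x)\mapsto\phi_Y^t(x)$ are bounded by $e^{Ckt}(T+k)^{Ck}$.
\end{lemma}

\begin{proof}
Extend $Y$ to a neighbourhood of $M$ by the analytic tubular retraction. Fix $r$. Choose $A=(T+r)^C$ with $|D^jY|\leq A^j$ for $1\leq j\leq r$, and a constant $L\geq1$ with $|DY|\leq L$. Put $B=2(rA)^2$. We claim that $|D_x^k\phi^t|\leq k!\,B^{k-1}e^{Lkt}$ for $1\le k\leq r$.

For $k=1$ this is Gronwall's inequality. For $k\geq2$, the difference $\partial_tD^k\phi^t-DY\cdot D^k\phi^t$ is a sum over the partitions of $\{1,\dots,k\}$ into $j\geq2$ blocks. By induction its norm is at most
\[
\sum_{j=2}^k\frac{k!}{j!}\binom{k-1}{j-1}A^jB^{k-j}e^{Lkt}
\leq k!\,B^ke^{Lkt}\sum_{j\geq2}\Big(\frac{rA}{B}\Big)^j\leq k!\,B^{k-1}e^{Lkt}.
\]
Integration gives the claim, and we take $r=k$. To include derivatives in $t$, apply the claim to the field $sY$, with $s\in[0,2]$ as an additional constant coordinate, at time $\max(t,1)$.
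\end{proof}

\begin{lemma}\label{Lcover}
Let $Y_T\to R_\lambda$ in $C^\infty$, and put $\delta=\exp(-T^{2/3})$. Then $M$ is covered by at most $e^{(h+o(1))T}$ sets whose images under $\phi^t_{Y_T}$ have diameter at most $\delta$ for $0\leq t\leq T+1$.
\end{lemma}

\begin{proof}
Call a map $k$-small if its derivatives of orders $1,\dots,k$ have norm at most $1$. Yomdin's lemma \cite{Y2}, in the form of \cite[\S3]{Gr}, provides $c=c(k,n,q)$ with the following property. Let $\sigma:[0,1]^{2n+1}\to\R^q$ be $k$-small, and let the derivatives of orders $1,\dots,k$ of $g:\R^q\to\R^q$ be bounded by $L\geq1$. Then the preimage of any unit ball under $g\sigma$ is covered by the images of at most $cL^{(2n+1)/k}$ self-maps $\psi$ of the cube such that $\psi$ and $g\sigma\psi$ are $k$-small.

Extend the $Y_T$ to compactly supported fields on $\R^q$, bounded in every $C^k$. Fix $k$, $N$ and $\epsilon>0$. The map $g=\phi^N_{Y_T}$ satisfies $|Dg|\leq e^{CN}$, with $C$ independent of $k$ and $N$. After dilating $\R^q$ by a factor depending on $k$ and $N$, the same bound holds for the derivatives up to order $k$.

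Choose $S$ so that $M$ is covered by at most $e^{(h+\epsilon)S}$ sets which keep diameter at most $1/2$ under the Reeb flow during $[0,S]$. For large $T$ they keep diameter at most $1$ under the flow of $Y_T$. Intersecting their preimages at the times $0,S,2S,\dots$ gives $O(e^{(h+\epsilon)T})$ sets which keep diameter at most $1$ during $[0,T+N+1]$.

Apply Yomdin's lemma $m=\lceil(T+1)/N\rceil$ times. Each of these sets is then covered by $O((ce^{CN/k})^m)$ parametrised cubes $\sigma$ such that $g^i\sigma$ is $1$-Lipschitz for all $i\leq m$. Cutting each cube into $O(\delta^{-2n-1})=e^{o(T)}$ pieces gives sets of the required kind. Their number has exponential rate at most $h+\epsilon+C/k+(\log c)/N$. Now let $N\to\infty$, then $k\to\infty$ and $\epsilon\to0$.
\end{proof}

\noindent\textit{Proof of Theorem~\ref{T1}.}

\medskip
\textbf{Step 1: The perturbations.}
Extend $\lambda$ to a compactly supported $1$-form on $\R^q$, convolve it with a Gaussian of width $T^{-2}$, and restrict it to $M$. The result is a tame contact form $\alpha_0$, whose kernel may differ from $\xi$, with $\|\alpha_0-\lambda\|_{C^k}=O(T^{-2})$ for each $k$. Its Reeb field $Y_0$ is tame.

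Fix finitely many disjoint analytic discs $\Sigma_i=\{y\in\R^{2n}:|y|\leq4\}$ transverse to $R_\lambda$, such that every orbit meets the part $|y|<1$ of some disc. By compactness this remains true for nearby vector fields. For a small fixed $\ell>0$, the flow of $Y_0$ gives disjoint boxes $[-\ell,\ell]\times\Sigma_i$ with tame coordinates $(s,y)$. In these boxes $\alpha_0=ds+\alpha_0|_{\Sigma_i}$. Put $\omega=d\alpha_0|_{\Sigma_i}$, and define $X_G$ by $i_{X_G}\omega=dG$.

We perturb in $j_*=\lfloor(\log T)^2\rfloor$ stages, using the scales
\[
\rho_j=\exp(-T^{4j}),\qquad a_j=\rho_j^{T^2},\qquad \nu_j=\rho_j^{T^3},\qquad\text{so that }\ \rho_{j+1}=\nu_j^{T}.
\]
Take a Gevrey function $\zeta(y)$ supported in $|y|<4$ and equal to $1$ on $|y|\leq3$. Take uniformly tame functions $\chi_1(s),\dots,\chi_{j_*}(s)$ of integral $1$, supported in disjoint subintervals of $(0,\ell)$, each interval lying to the left of the previous one. Let $\mathcal Q$ be the space of tuples of polynomials in $y$, one for each disc, of degree at most $12T/\ell+2$. We give it the Euclidean norm of the coefficients; its dimension is at most $T^C$. For $p_j\in\mathcal Q$ with $|p_j|\leq a_j$ put
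\[
\alpha_j=\alpha_{j-1}+\chi_j\,\zeta p_j\,ds,\qquad Y_j=Y_{j-1}+\chi_jX_{\zeta p_j}.
\]
Then $Y_j$ spans $\ker d\alpha_j$. Uniformly in $j$ and in the choices, $Y_j$ is tame, and $\alpha_j-\lambda$ and $Y_j-R_\lambda$ are $O(T^{-2})$ in each $C^k$.

Successive intersections of an orbit with the discs are at least $\ell$ apart in time. An orbit segment of duration at most $3T$ with both ends in the part $|y|\leq3$ of $\Sigma_i$ has a holonomy map, which preserves $\omega$. By Gronwall's inequality, the holonomy is defined within distance $1/E$ of the initial point and of the given parameters. There the holonomy, its inverse and the travel time have $C^3$ norm at most $E$, jointly in the point and the parameters.

\medskip
\textbf{Step 2: Choosing the polynomials.}
We claim that the $p_j$ can be chosen so that the flow of $Y=Y_{j_*}$ has the following property for every $j\leq j_*$.

\begin{itemize}
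\item[$(*)_j$] Let $x\in\Sigma_i$ with $|x|\leq1$. Suppose that the first return of $x$ to the closed ball $B(x,\rho_j)\subset\Sigma_i$ takes time at most $2T$ and lands in $B(x,\rho_{j+1})$. Then its holonomy $F$ satisfies $\|(DF(x)-z)^{-1}\|\leq1/\nu_j$ for every root of unity $z$ of order at most $2T/\ell$.
\end{itemize}

Suppose that $p_1,\dots,p_{j-1}$ have been chosen. Drop the index $j$ from $\rho_j,a_j,\nu_j$, and put $\eta=\nu/\rho$. Fix a $\nu$-dense set of at most $C\nu^{-2n}$ points in the parts $|y|\leq1$ of the discs. Call a point $x$ of this set a \emph{test point} if its $Y_{j-1}$-orbit returns to $B(x,\rho/2)$ within time $3T$. Let $F_p$ be the holonomy of $Y_{j-1}+\chi_jX_{\zeta p}$ near the first such return. A parameter $p$ with $|p|\leq a$ is \emph{bad} for $(x,z)$ if
\[
|F_p(x)-x|\leq\eta\quad\text{and}\quad|DF_p(x)w-zw|\leq\eta\quad\text{for some unit vector }w\in\mathbb C^{2n}.
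\]

It suffices to find $p_j$ which is bad for no pair $(x,z)$. Indeed, let $x$ be as in $(*)_j$, and let $x'$ be a point of the dense set within $\nu$ of $x$. The $Y_{j-1}$-orbit of $x'$ stays within $Ea\ll\rho$ of the $Y$-orbit of $x$. So $x'$ is a test point, and its first return corresponds to that of $x$. Whatever the later choices are, the $1$-jets of $F$ at $x$ and of $F_{p_j}$ at $x'$ differ by at most $E(\nu+a_{j+1})\leq\eta/4$. Hence $|F_{p_j}(x')-x'|\leq\eta$. As $p_j$ is not bad, $|DF(x)w-zw|\geq\eta/2\geq\nu$ for all unit vectors $w$.

Fix a pair $(x,z)$, and let $K$ denote quantities of the form $\rho^{-CT}$. Let $x_1,\dots,x_m$ be the intermediate intersections of the segment with $\Sigma_i$. Then $m\leq3T/\ell$ and $|x_l-x|>\rho/2$. For $(v,\theta)\in\R^{2n}\times\R$ put
\[
G(y)=v\cdot(y-x)+\tfrac{\theta}{2}|y-x|^2,\qquad \Pi(y)=\prod_{l=1}^m|y-x_l|^4,\qquad \sigma=|v|+|\theta|.
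\]
Let $p_{v,\theta}$ be $\Pi$ times the quadratic Taylor polynomial of $G/\Pi$ at $x$, and let it be zero on the other discs. It has the $2$-jet of $G$ at $x$ and zero $2$-jet at each $x_l$, and $|p_{v,\theta}|\leq K\sigma$. These polynomials form a subspace $\mathcal V\subset\mathcal Q$ of dimension $2n+1$.

We have $Y_{j-1}=\partial_s$ from the disc up to and across the support of $\chi_j$. So the derivative of $F_p$ at $p=0$ in the direction $p_{v,\theta}$ has the same $1$-jet at $x$ as $DF_0\cdot X_G$. Define the matrix $N$ by $\omega_x(Nu,u')=u\cdot u'$. Then $X_G(x)=Nv$ and $DX_G(x)=\theta N+O(|v|)$.

Suppose that $p$ and $p'=p+p_{v,\theta}$ are both bad, with vectors $w,w'$ such that $|w-w'|\leq1/2$. Write $P=DF_p(x)$ and $P'=DF_{p'}(x)$. The $C^3$ bound on the holonomy gives
\[
F_{p'}(x)-F_p(x)=PNv+O(aK\sigma),\qquad P'-P=\theta PN+O(E|v|+aK\sigma).
\]
The first equation shows that $|v|\leq E\eta+aK\sigma$. Let $y=F_p(x)$, and extend $\omega$ complex bilinearly. Since $F_p$ preserves $\omega$ and $|z|=1$,
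\[
\omega_y(Pw',\overline{Pw})=\omega_x(w',\bar w),\qquad
\omega_y(P'w',\overline{Pw})=\omega_x(w',\bar w)+O(\eta).
\]
Subtracting, we obtain $|\theta\,\omega_x(Nw',\bar w)|\leq E\eta+aK\sigma$. But $|\omega_x(Nw',\bar w)|=|w'\cdot\bar w|\geq1/2$, and $aK\to0$. Therefore $\sigma\leq E\eta$ and $|p-p'|\leq K\eta$.

Cover the unit sphere of $\mathbb C^{2n}$ by a fixed number of sets of diameter $1/2$. We see that in each translate of $\mathcal V$ the bad parameters lie in $C$ balls of radius $K\eta$. By Fubini's theorem and the bound on $\dim\mathcal Q$, they fill a proportion at most $(K\eta/a)^{2n+1}$ of the ball $|p|\leq a$. The sum over all pairs $(x,z)$ is at most
\[
CT^2\nu^{-2n}(K\eta/a)^{2n+1}\leq\nu\rho^{-CT^2}<1 .
\]
So $p_j$ exists.

\medskip
\textbf{Step 3: Non-degeneracy of all closed orbits.}
Consider a closed orbit of $Y$ of period at most $2T$, possibly multiply covered. Choose on it a point $x\in\Sigma_i$ with $|x|<1$, and let $H$ be the holonomy of the whole orbit. We claim that
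\begin{equation}\label{nondeg}
\|(DH(x)-1)^{-1}\|\leq1/\rho_{j_*+1}.
\end{equation}

Let $t_j\in[\ell,2T]$ be the first return time of $x$ to $B(x,\rho_j)$. This sequence is non-decreasing. Suppose that $t_j<t_{j+1}<t_{j+2}$. The orbit of $x$ stays within $E\rho_{j+1}\ll\rho_j$ of the orbit of $\phi^{t_{j+1}}(x)$. It therefore meets $B(x,\rho_j)$ at a positive time within $\ell/2$ of $t_{j+2}-t_{j+1}$. As $t_{j+1}\geq t_j+\ell$, it follows that $t_{j+2}\geq2t_j$. This cannot hold for all $j<j_*$. Hence $t_j=t_{j+1}$ for some $j\leq j_*$, and $(*)_j$ applies to the holonomy $F$ of this return.

Near $x$ the map $F$ has Lipschitz constant at most $e^{Ct_j}$, and $|F(x)-x|\leq\rho_{j+1}$. So up to time $2T$ the iterates of $x$ under $F$ stay within $E\rho_{j+1}$ of $x$. Between two iterates the orbit is $E\rho_{j+1}$-close to its initial segment, and so does not pass through $x$. Thus $H=F^m$ with $m\leq2T/\ell$. With $P=DF(x)$, the chain rule gives $DH(x)=P^m+O(E\rho_{j+1})$. Finally
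\[
(P^m-1)^{-1}=\frac1m\sum_{z^m=1}z\,(P-z)^{-1}
\]
has norm at most $1/\nu_j$. Since $E\rho_{j+1}\leq\nu_j/2$, the norm in \eqref{nondeg} is at most $2/\nu_j$, and the claim follows.

\medskip
\textbf{Step 4: Counting.}
Mark each closed orbit of $Y$ of period $t\leq T+1$ by a point $x$ as in Step 3. Sort the orbits by the disc containing $x$, by a set of Lemma~\ref{Lcover} containing $x$, and by an interval of length $\delta$ containing $t$. There are at most $e^{(h+o(1))T}$ classes. We show that each has $e^{o(T)}$ elements.

Put $m=\lceil\sqrt T\rceil$, $\rho=\rho_{j_*+1}$ and $r=T^{4j_*+5}$, so that $e^{-r}=\rho^T$. In charts, consider the map
\[
\mathcal F(t,x_0,\dots,x_{m-1})=\big(\phi_Y^{t/m}(x_l)-x_{l+1}\big)_{l\in\Z/m},\qquad x_0\in\Sigma_i,\quad x_1,\dots,x_{m-1}\in M .
\]
It has $m(2n+1)$ variables and as many components. The orbits in one class give distinct zeros of $\mathcal F$. In the supremum norm they all lie within $C\delta$ of one such zero $u_*$.

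On the ball of twice that radius, Lemma~\ref{Lflow} gives $|D^k\mathcal F|\leq e^{Ck\sqrt T}$ for $1\leq k\leq r+1$. Hence the Taylor polynomial $\mathcal P$ of $\mathcal F$ at $u_*$, of degree $r$, satisfies
\[
\|\mathcal F-\mathcal P\|_{C^1}\leq e^{C(r+1)\sqrt T}(C\delta)^r\leq e^{-r}=\rho^T
\]
on this ball.

Let $u_0$ be the zero given by an orbit of the class. In the linearised equations at $u_0$, eliminate $x_1,\dots,x_{m-1}$ and project to $T\Sigma_i$ along $Y$. What remains is the operator $DH(x)-1$. So \eqref{nondeg} gives $\|D\mathcal F(u_0)^{-1}\|\leq E/\rho\leq\rho^{-2}$. As $|D^2\mathcal F|\leq\rho^{-1}$, the map $\mathcal F$ is injective on $B(u_0,3\rho^4)$. The balls $B(u_0,\rho^4)$ of different orbits are therefore disjoint. Moreover $u\mapsto u-D\mathcal F(u_0)^{-1}\mathcal P(u)$ is a contraction of $B(u_0,\rho^4)$, so this ball contains a non-degenerate zero of $\mathcal P$. By B\'ezout's theorem the class has at most
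\[
r^{m(2n+1)}=\exp\big(O(\sqrt T\,(\log T)^3)\big)=e^{o(T)}
\]
elements.

\medskip
\textbf{Step 5: End of the proof.}
The Reeb field of $\alpha_{j_*}$ is $(1+O(T^{-2}))Y$. Its closed orbits of period at most $T+\frac12$ are thus non-degenerate, and there are at most $e^{(h+o(1))T}$ of them. Gray's theorem, applied to the linear path from $\lambda$ to $\alpha_{j_*}$, gives a diffeomorphism pulling $\alpha_{j_*}$ back to $e^g\lambda$, with $\|g\|_{C^2}=O(T^{-2})$. An arbitrarily small change of $g$ makes the form non-degenerate without creating orbits of period at most $T$. \qed

\section{Versions of contact homology}\label{S3}

\subsection{The contact homology algebra}\label{S31}

Let $\lambda$ be non-degenerate. Let $V(\lambda)$ be the $\Q$-vector space spanned by the good closed orbits. It is graded mod $2$ by the sign of $\det(1-P)$, where $P$ is the linearised return map. Simple orbits and their odd covers are good. Let $A(\lambda)$ be the free graded commutative unital algebra on $V(\lambda)$. The action $\Act$ of a monomial is the sum of the periods of its factors.

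Call a linear map $L:A(\lambda^+)\to A(\lambda^-)$ \emph{admissible} if, for $k\geq0$, every monomial occurring in $L(\gamma_1\cdots\gamma_k)$ is a product of monomials $w_1\cdots w_k$ such that
\begin{itemize}
\item $\Act(w_i)\leq\Act(\gamma_i)$, and
\item $w_i=1$ only if $\gamma_i$ is contractible.
\end{itemize}
We write $L_1:V(\lambda^+)\to V(\lambda^-)$ for the linear part of $L$.

We use the following consequences of \cite[Theorem 1.1, and Lemma 1.2 with its proof]{P}. The auxiliary choices are a compatible complex structure $J$ on $\xi$ and perturbation data. For constant multiples of a form we keep the same data on the symplectisation, so that $A(c\lambda)$ is $A(\lambda)$ with actions multiplied by $c$.

\begin{itemize}
\item[(P1)] $A(\lambda)$ has an admissible differential $d$ satisfying the Leibniz rule. Suppose that $\gamma'$ occurs in $d_1\gamma$ and that $\Act(\gamma)-\Act(\gamma')$ is less than the least period. Then $\gamma$ is joined to $\gamma'$ by a chain of non-trivial holomorphic cylinders in $\R\times M$.
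\item[(P2)] If $\lambda^+>\lambda^-$, there is an admissible map of differential graded algebras $\Phi:A(\lambda^+)\to A(\lambda^-)$. It is a quasi-isomorphism.
\item[(P3)] If $\lambda^0>\lambda^1>\lambda^2$, then $\Phi^{12}\Phi^{01}-\Phi^{02}=d\mathsf K+\mathsf Kd$ for an admissible linear map $\mathsf K$.
\item[(P4)] If $\lambda^\pm$ are constant multiples of $\lambda$, then $\Phi$ can be chosen admissible as a self-map of $A(\lambda)$, with $\Phi_1$ equal to the identity plus terms which strictly lower the $\lambda$-action.
\end{itemize}

Admissibility holds because empty moduli spaces have virtual count zero. All these maps count unions of genus zero buildings with one positive end each. We take the almost complex structures cylindrical above $\lambda^+$ and below $\lambda^-$, and apply Stokes' theorem to each building. Under the hypothesis in (P1) the building has too little $d\lambda$-area to contain a plane, so it is a chain of cylinders. It follows from (P1) that $d\gamma$ is a polynomial in orbits strictly shorter than $\gamma$.

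\subsection{Short action windows}

Excluding bubbles by a short action window is an old idea, used for example by Chekanov \cite{Che}. Here it takes the following form.

\begin{lemma}\label{Llin}
Let $L:A(\lambda^0)\to A(\lambda^1)$ and $L':A(\lambda^1)\to A(\lambda^2)$ be admissible. Then $(L'L)_1-L_1'L_1$ lowers the action by at least the least period of $\lambda^1$. It vanishes on $\gamma$ if $\lambda^1$ has no contractible orbit of action at most $\Act(\gamma)$.
\end{lemma}

\begin{proof}
A term $\gamma'$ of the difference, evaluated on $\gamma$, occurs in $L'(\gamma_1\cdots\gamma_k)$ for a monomial $\gamma_1\cdots\gamma_k$ of $L\gamma$ with $k\geq2$. Then one $w_i$ is $\gamma'$, and another $w_j$ is $1$. So $\gamma_j$ is contractible and $\Act(\gamma')\leq\Act(\gamma_i)\leq\Act(\gamma)-\Act(\gamma_j)$.
\end{proof}

Let $I=(a,b]$ be shorter than the least period. By the lemma, $d_1$ induces a differential on $V^{\leq b}/V^{\leq a}$. Its homology is $CH^I(\lambda)$. Increasing the endpoints of $I$ gives \emph{natural maps} between these groups. Among forms whose least periods exceed the length of $I$, the maps $\Phi_1$ induce maps $CH^I(\lambda^+)\to CH^I(\lambda^-)$. By the lemma and (P3), these are compatible with composition.

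Now let $\lambda$ be any contact form. Fix $\tau\in(0,1)$ such that no form $C^2$-close to $\lambda$ has a closed orbit of period at most $2\tau$. We define $b_\epsilon(\lambda,t)$ as in the introduction, for $0<\epsilon<\tau/4$ and $t\geq2\epsilon$.

\subsection{Linearised and cylindrical contact homology}

An \emph{augmentation} is a unital map of differential graded algebras $e:A(\lambda)\to\Q$. The linearised complex is $\ker e/(\ker e)^2$. We identify it with $V(\lambda)$, using the generators $\gamma-e(\gamma)$, and call its differential $d_e$. Its filtered homology is $LCH^{\leq T}_e(\lambda)$. This group only requires $e$ to be defined on the subalgebra generated by the orbits of action at most $T$. Linearisation is functorial for maps which preserve augmentations, and admissible maps have filtered linearisations.

The terms of $d_e-d_1$ come from monomials of length at least two. They therefore lower the action by at least the least period, and $d_e=d_1$ in every short window.

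If there is no contractible orbit of action at most $T$, then sending all orbits to zero is an augmentation in this range, with $d_e=d_1$. The resulting group is the cylindrical contact homology $CH^{\leq T}(\lambda)$. It splits over the free homotopy classes. By the Arzel\`a--Ascoli theorem, it is defined for all non-degenerate forms sufficiently close to a hypertight one.

\section{Growth of the rank and lower bounds for $\htop$}\label{S4}

\noindent\textit{Proof of Theorem~\ref{T2}.}
Fix $0<\epsilon<\tau/4$. We prove the inequalities with $\hbar_\epsilon$ in place of $\hbar$.

\medskip
\textbf{Step 1: $\hbar_\epsilon(\lambda)\leq\htop(\lambda)$.}
Put $\kappa=1+\epsilon/(2t+2)$. Let $\mu$ be a non-degenerate form with least period greater than $\tau$, such that $\kappa^{-1}\lambda<\mu<\kappa\lambda$. We claim that
\begin{equation}\label{sandwich}
b_\epsilon(\lambda,t)\leq P_\mu(t+1).
\end{equation}
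For $\lambda'$ close to $\lambda$ we have $\kappa^{-1}\lambda'<\mu<\kappa\lambda'$. With $I=(t-\frac32\epsilon,t+\frac32\epsilon]$ we obtain maps
\[
CH^{\kappa^{-1}I}(\lambda')=CH^I(\kappa\lambda')\longrightarrow CH^I(\mu)\longrightarrow CH^I(\kappa^{-1}\lambda')=CH^{\kappa I}(\lambda').
\]
By (P4), their composition is the natural map composed with an automorphism. So this natural map has rank at most $P_\mu(t+1)$. Multiplication by $\kappa^{\pm1}$ moves the endpoints of $I$ by at most $\epsilon/2$. The map defining $b_\epsilon(\lambda,t)$ thus factors through this natural map, and \eqref{sandwich} follows.

In particular every $b_\epsilon(\lambda,t)$ is finite. For large $t$ we may take for $\mu$ the form $\lambda_T$ of Theorem~\ref{T1}, with $T=\lceil t+1\rceil$. This gives $\hbar_\epsilon(\lambda)\leq\htop(\lambda)$.

\medskip
\textbf{Step 2: From windows to linearised homology.}
Let $B(T)$ be the sum of the numbers $b_\epsilon(\lambda,t)$ over the positive multiples $t\leq T+\epsilon$ of $2\epsilon$. Its exponential growth rate is at most $\hbar_\epsilon(\lambda)$. Given $T$, we claim that for all non-degenerate $\lambda'$ close enough to $\lambda$, and all augmentations $e$ defined up to action $T+1$,
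\begin{equation}\label{link}
\rank\big(LCH_e^{\leq T}(\lambda')\to LCH_e^{\leq T+1}(\lambda')\big)\leq B(T).
\end{equation}

Choose a basis of $V^{\leq T+1}(\lambda')$, adapted to the filtration, in which $d_e$ is in normal form. This means that the basis consists of pairs $x,y$ with $d_ex=y$, and of unpaired cycles. The rank in \eqref{link} is the number of unpaired cycles of action at most $T$. Recall that $d_e=d_1$ in short windows. So the unpaired cycles with action in $(t-\epsilon,t+\epsilon]$ give independent elements of the image of
\[
CH^{(t-2\epsilon,\,t+\epsilon]}(\lambda')\to CH^{(t-\epsilon,\,t+2\epsilon]}(\lambda').
\]
For $\lambda'$ close to $\lambda$, this image has dimension at most $b_\epsilon(\lambda,t)$ for each of the finitely many $t$ concerned. This proves \eqref{link}.

For the remaining steps fix constants $0<c<\min f$ and $C>\max f$. Given $T$, choose a non-degenerate $\lambda'$ with $c\lambda_0<\lambda'<C\lambda_0$ for which \eqref{link} holds at $CT$. We show that the rank defining $\Gamma$ at $T$ is at most $B(CT)$. Then $\Gamma\leq C\hbar_\epsilon(\lambda)$, and the theorem follows by letting $C\to\max f$.

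\medskip
\textbf{Step 3: Case (a).}
Put $S=(CT+1)/c$. Let $\lambda_0'$ be non-degenerate and so close to $\lambda_0$ that $c\lambda_0'<\lambda'<C\lambda_0'$ and that $\lambda_0'$ has no contractible orbit of period at most $S$. Consider the maps
\[
A(C\lambda_0')\xrightarrow{\ \Phi\ }A(\lambda')\xrightarrow{\ \Psi\ }A(c\lambda_0'),
\]
restricted to the subalgebras generated by the orbits of action at most $CT+1$. The outer two have the augmentation $e_0$ which kills all orbits. Put $e=e_0\Psi$.

By (P3), $\Psi\Phi=\Phi'+d\mathsf K+\mathsf Kd$, with $\Phi'$ as in (P4). By admissibility the right side has no constant term on any generator, so $e\Phi=e_0$. The linearisations of $\Phi$ and $\Psi$ therefore compose to $(\Psi\Phi)_1$. By Lemma~\ref{Llin},
\[
(\Psi\Phi)_1=\Phi'_1+d_1\mathsf K_1+\mathsf K_1d_1 .
\]
Hence, up to an automorphism, the map $CH^{\leq T}(\lambda_0')\to CH^{\leq S}(\lambda_0')$ factors through the map $LCH_e^{\leq CT}(\lambda')\to LCH_e^{\leq CT+1}(\lambda')$. Thus $\rk(T)\leq B(CT)$.

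\medskip
\textbf{Step 4: Case (b).}
Property (P3) gives only a chain homotopy. We obtain a homotopy of algebras as Chaidez does in \cite{Cha}. Write $A=A(C\lambda_0)$ and $V=V(C\lambda_0)$, and let $\Phi:A\to A(\lambda')$ be the quasi-isomorphism of (P2). Both algebras are cofibrant, since $d\gamma$ involves only shorter orbits. So $\Phi$ is a homotopy equivalence \cite{Hi,Cha}. That is, with $\Omega=\Q[s,ds]$, there are maps of differential graded algebras
\[
\Psi:A(\lambda')\to A,\qquad H:A\to A\otimes\Omega,\qquad H|_{s=0}=\mathrm{id},\quad H|_{s=1}=\Psi\Phi .
\]
We need no control of the action for $\Psi$ or $H$. Put $e=e_0\Psi$.

Linearise the $\Omega$-algebra $A\otimes\Omega$ at the map $(e_0\otimes1)H:A\to\Omega$. This gives a complex $L=V\otimes\Omega$, filtered by action. On its associated graded complex only the differential of $\Omega$ remains. So evaluation at $s=0$ and at $s=1$ gives maps
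\[
(V,d_{e_0})\longleftarrow L\longrightarrow(V,d_{e\Phi})
\]
which are quasi-isomorphisms at every level of the filtration. We may thus replace $e_0$ by $e\Phi$ in the rank defining $\Gamma$.

The linearisation of $H$ is a chain map $L\to(V,d_{e_0})\otimes\Omega$. It is the identity at $s=0$, so it is a quasi-isomorphism. Evaluating at $s=1$, we see that the linearisation of $\Psi\Phi$ is a quasi-isomorphism. Hence $\Phi$ induces an injection $LCH_{e\Phi}(\lambda_0)\to LCH_e(\lambda')$. It maps the image of $LCH^{\leq T}_{e\Phi}(\lambda_0)$ into the image of $LCH_e^{\leq CT}(\lambda')$. By \eqref{link}, the latter has dimension at most $B(CT)$. \qed

\section{Hyperbolic sets and contact 3-manifolds}\label{S5}

We follow the strategy of \cite{CGG,CGGM}: a curve with an end in a hyperbolic set has energy bounded below, independently of the period. Bounds of this kind in symplectisations were proved by Cristofaro-Gardiner and Prasad \cite{CP}. For cylinders there is a short direct argument, which is uniform in the contact form.

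Fix a compatible complex structure $J$ on $\xi$, and use it for all contact forms. Let $u=(a,v)$ be a holomorphic cylinder in $\R\times M$ for a non-degenerate form $\lambda'$. We parametrise it by $z=s+it\in\mathbb C/iT\Z$, where $T$ is the period of its positive end. Its \emph{area} $\int v^*d\lambda'$ is the difference of the periods of its ends. The area vanishes only for trivial cylinders.

\begin{lemma}\label{Lslow}
For every $\eta>0$ there are $\epsilon_0>0$ and a neighbourhood of $\lambda$ with the following property. For non-degenerate $\lambda'$ in this neighbourhood, every cylinder of area at most $\epsilon_0$ satisfies $|v_t-R_{\lambda'}(v)|\leq\eta$ everywhere.
\end{lemma}

\begin{proof}
Let $\pi$ be the projection to $\xi$ along $R_{\lambda'}$. The Cauchy--Riemann equations are
\[
a_s=\lambda'(v_t),\qquad a_t=-\lambda'(v_s),\qquad\pi v_t=J\pi v_s .
\]
Hence $\Delta a=|\pi v_s|^2$, and $\int\Delta a$ is the area. The function $g=a_s-ia_t-1$ is bounded, tends to $0$ as $s\to+\infty$, and satisfies $\partial_{\bar z}g=\frac12\Delta a$. By Liouville's theorem,
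\[
g(z)=\frac1T\int_{\mathbb C/iT\Z}\frac{\Delta a(w)}{e^{2\pi(z-w)/T}-1}\,d^2w .
\]
The kernel is bounded by $C(\operatorname{dist}(z,w)^{-1}+T^{-1})$, and $T\geq\tau$. So for every disc $D\subset\mathbb C$ of radius $\rho\leq1$,
\begin{equation}\label{potential}
\int_D|g|\leq C\rho\cdot\operatorname{area}(u),
\end{equation}
with $C$ independent of $T$.

Take cylinders $u_k$ for forms $\lambda_k\to\lambda$, with areas tending to zero, and take any points $z_k$. Put $G_k=\max(1,\sup|du_k|)$, which is finite. The maps $z\mapsto u_k(z_k+z/G_k)$ on the unit disc have bounded gradient. After translations in $\R$, a subsequence converges in $C^\infty_{loc}$ to a holomorphic map $(\tilde a,\tilde v)$ with $\pi\,d\tilde v=0$. By \eqref{potential} with $\rho=1/G_k$, we have $\tilde a_s-i\tilde a_t=\lim1/G_k$.

If $G_k\to\infty$ along a subsequence, the limit is therefore constant. This is impossible if we choose $z_k$ with $|du_k(z_k)|\geq G_k/2$. So $G_k$ is bounded. The description of the limit now shows that $\partial_tv_k-R_{\lambda_k}(v_k)$ tends to zero at $z_k$, for every choice of the points $z_k$.
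\end{proof}

\begin{lemma}\label{Liso}
Let $\Lambda$ be a compact hyperbolic invariant set of the Reeb flow of $\lambda$. There is $\epsilon_0>0$ with the following property. Let $\gamma\subset\Lambda$ be a closed orbit, and let $\lambda'$ be non-degenerate and sufficiently close to $\lambda$, depending on $\gamma$. Then the continuation $\gamma'$ of $\gamma$ is not an end of a non-trivial cylinder of area at most $\epsilon_0$.
\end{lemma}

\begin{proof}
For a section $w$ of $\gamma^*\xi$, let $\mathcal Lw$ be its derivative with respect to the linearised flow. On $\Lambda$ we have $\xi=E^s\oplus E^u$. Integrate the stable part of $\mathcal Lw$ from the past and the unstable part from the future. This gives $\|w\|_\infty\leq C\|\mathcal Lw\|_\infty$, with $C$ depending only on $\Lambda$. For $\lambda'$ close to $\lambda$, the same holds along $\gamma'$ with constant $2C$.

The map $(\theta,w)\mapsto\exp_{\gamma'(\theta)}w$ is a local diffeomorphism, with uniform bounds, on a disc bundle of uniform radius $2\delta$ in $\gamma'^*\xi$. Suppose that a loop $v$ with $|\dot v-R_{\lambda'}(v)|\leq\eta$ lifts to a loop going once around the part $|w|\leq\delta$ of this bundle. For small $\delta$ and $\eta$, the lift is the graph of a section $w$ with $|\mathcal Lw|\leq C(|w|^2+\eta)$. Hence
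\begin{equation}\label{gap}
\|w\|_\infty\leq C'(\|w\|_\infty^2+\eta),
\end{equation}
with $C'$ independent of $\gamma$. Choose $\delta$ and $\eta$ with $C'\delta\leq1/4$ and $C'\eta\leq\delta/4$. Then \eqref{gap} forces $\|w\|_\infty\leq\delta/2$.

Take $\epsilon_0$ from Lemma~\ref{Lslow}, and let $(a,v)$ be a cylinder of area at most $\epsilon_0$ with one end at $\gamma'$. The loops $v(s,\cdot)$ lift as above when $s$ is near this end. By continuity and \eqref{gap} they lift for all $s$, with $\|w\|_\infty\leq\delta/2$. So the orbit at the other end lifts too. For this orbit \eqref{gap} holds with $\eta=0$, which gives $w=0$. Both ends are thus $\gamma'$, and the area is zero.
\end{proof}

\noindent\textit{Proof of Theorem~\ref{T3}.}
Let $\Lambda$ be a locally maximal hyperbolic set, and let $4\epsilon<\min(\epsilon_0,\tau)$. Consider the finitely many simple closed orbits in $\Lambda$ with period in $(t-\epsilon,t+\epsilon)$, and take $\lambda'$ close to $\lambda$. By (P1) and Lemma~\ref{Liso}, the continuations of these orbits span a direct summand with zero differential in both windows defining $b_\epsilon(\lambda,t)$. So $b_\epsilon(\lambda,t)$ is at least their number.

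It follows that $\hbar(\lambda)$ is at least the exponential growth rate of the simple closed orbits in $\Lambda$. By Bowen \cite{Bo}, this rate is the topological entropy of the flow on $\Lambda$. So far the dimension was arbitrary. For a smooth flow without fixed points on a closed $3$-manifold, a positive topological entropy is the supremum of the entropies of the locally maximal hyperbolic sets. This is Katok's theorem \cite{Kat} in its version for flows \cite{LY,LS}. Hence $\hbar(\lambda)\geq\htop(\lambda)$, and Theorem~\ref{T2} gives the reverse inequality. \qed

\section{Non-fillable manifolds with nilpotent fundamental group}\label{S6}

\noindent\textit{Proof of Theorem~\ref{T4}.} Let $n\geq3$.

\medskip
\textbf{Step 1: A Liouville domain and a symplectomorphism.}
Take an abelian variety of dimension $n+1$. A sufficiently ample linear system on it contains a hypersurface with exactly one singular point, of any prescribed isolated type. We prescribe
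\[
z_0^3+z_1^2+\dots+z_n^2\quad(n\text{ odd}),\qquad z_0^7+z_1^3+z_2^2+\dots+z_n^2\quad(n\text{ even}).
\]
Let $X$ be a nearby smooth member of the system. Let $D\subset X$ be a smooth divisor cut out by a member which avoids the singular point. Removing a small standard neighbourhood of $D$ from $X$ gives a Liouville domain $(W,\beta)$ of Weinstein type. Its boundary is a circle bundle over $D$, and the Reeb flow rotates the fibres. The domain contains the Milnor fibre $U$ with its Lagrangian vanishing spheres $L_i$. The set $U$ is simply connected and has connected complement.

Since $n\geq3$, the map $\pi_1(\partial W)\to\pi_1(W)$ is an isomorphism, and $\pi_1(D)=\Z^{2n+2}$ by the Lefschetz theorem. The Euler class of the circle bundle comes from the abelian variety, so it vanishes on $\pi_2(D)$. Hence $G=\pi_1(\partial W)$ is a central extension of $\Z^{2n+2}$ by the infinite cyclic group generated by the fibre $c$. In particular $G$ is nilpotent.

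Let $\tau_i$ be the Dehn twist in $L_i$. We choose a non-empty product $\phi$ of inverse twists $\tau_i^{-1}$ as follows.
\begin{itemize}
\item For odd $n$, the twists $\tau_1,\tau_2$ act on the span of $L_1,L_2$ as the standard generators of $SL_2(\Z)$, and $(\tau_1\tau_2)^6$ acts trivially. So every element of $SL_2(\Z)$ comes from a product of inverse twists. We take one with trace greater than $2$.
\item For even $n$, ten of the spheres have the intersection diagram $E_{10}$ \cite{Gab}. We take the product of their inverse twists. It acts on their span as a Coxeter element, whose only eigenvalue outside the closed unit disc is Lehmer's number \cite{McM}.
\end{itemize}
In both cases the spheres used are independent in $H_n(W;\Q)$, because their intersection form is non-degenerate. The map $\phi$ acts trivially on $H_*(W;\Q)$ modulo their span. So for some $\mu>1$ the Lefschetz numbers satisfy
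\begin{equation}\label{lef}
|L(\phi^k)|=\mu^k+O(1).
\end{equation}
Since $H^1_c(T^*S^n)=0$, we have $\phi^*\beta-\beta=dg$, with $\phi$ and $g$ supported in $U$.

\medskip
\textbf{Step 2: The contact manifold.}
Let $\widehat W$ be the completion, with radial coordinate $r$ and $\partial W=\{r=1\}$. Let $u:\widehat W\to[0,\infty)$ be smooth, zero on $W$, and an unbounded function of $r$ with $u'>0$ for $r>1$. Let $\chi:[0,1]\to[0,1]$ be smooth, equal to $0$ near $0$ and to $1$ near $1$. Fix $K>\max|\chi'|\max|g|$ and $K'>K+K^2$. In $\widehat W\times\R\times\R/\Z$, with Liouville form $\beta+p\,d\theta$, consider the compact region
\[
\{\,p^2+u\geq K^2,\quad p+u\leq K',\quad p\geq-2K\,\}.
\]
We modify it in two ways. First, we replace $W\times[K,K']\times\R/\Z$ by
\[
W\times[K,K']\times[0,1]\,\big/\,(x,p,1)\sim(\phi(x),p,0),
\]
with the form $\beta+d(\chi(\theta)g)+p\,d\theta$. Second, we collapse the $\theta$-circles at $p=-2K$, using a complex coordinate $z$ with $\pi|z|^2=p+2K$. The result is a compact symplectic manifold $Z$. It is a version of the handle attachment of Massot, Niederkr\"uger and Wendl \cite{MNW}.

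The boundary component $M=\{p^2+u=K^2\}$ is concave. The Liouville form restricts to a contact form $\lambda_0$ on it, and we put $\xi=\ker\lambda_0$. The other component $\{p+u=K'\}$ is convex for the primitive obtained by adding $2K\,d\theta$. It is the contact open book with page $W$ and monodromy $\phi$.

\medskip
\textbf{Step 3: There is no strong filling.}
A strong filling of $(M,\xi)$, glued to $Z$, would be a strong filling of this open book. Attaching a Weinstein handle along a copy of $L_i$ in a page composes the monodromy with $\tau_i$. So the open book with monodromy a single $\tau_i^{-1}$ would be strongly fillable. That manifold is the contact $(+1)$-surgery on $\partial(W\times\mathbb D)$ along a Legendrian sphere which is non-zero in $H_n(W\times\mathbb D;\Q)$. By Zhou \cite[Theorem 1.1 and Corollary 3.5]{Z}, such a surgery has no strong filling.

\medskip
\textbf{Step 4: The closed orbits of $\lambda_0$.}
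The manifold $M$ consists of the mapping torus of $\phi$ at $p=K$, a copy of $W\times S^1$ at $p=-K$, and the region $r>1$. The last is the product of $\partial W\times S^1$ with an interval. By van Kampen's theorem, $\pi_1(M)=G\times\Z$, which is nilpotent.

Over $W$, the Reeb field is a positive multiple of $\partial_\theta$ at $p=K$ and a negative multiple at $p=-K$. The closed orbits at $p=-K$ have classes $(1,-k)$ with $k\geq1$. Those at $p=K$ correspond to fixed points of the iterates $\phi^k$. They have class $(1,k)$, because $\phi$ is supported in the simply connected set $U$, whose complement is connected. For $r>1$, the Reeb field is a positive multiple of $u'(r)R_{\beta|\partial W}+2p\,\partial_\theta$. The closed orbits there have classes $(c^m,k)$ with $m\geq1$. Thus $\lambda_0$ is hypertight. For $k\geq1$, all its orbits in the class $(1,k)$ lie in the mapping torus and have period less than $2Kk$.

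\medskip
\textbf{Step 5: Exponential growth.}
Let $k$ be an odd prime and $S\geq2Kk$. For small $\delta>0$, the return map to $\{\theta=0,\ p>0\}$ is a self-map of $W'=\{r\leq1+\delta\}$ extending $\phi$, and its $k$-th power has no fixed point outside $W$.

Let $\lambda_0'$ be non-degenerate and sufficiently close to $\lambda_0$, with return map $\phi'$. By the Arzel\`a--Ascoli theorem, its orbits of class $(1,k)$ and period at most $S$ are exactly those through the fixed points of $\phi'^k$ in $W'$. They all have period less than $2Kk$. The fixed points of $\phi'$ and of $\phi'^k$ in $W'$ have total indices $L(\phi)$ and $L(\phi^k)$. An odd iterate of a non-degenerate fixed point has the same index as that point. So the summand of $CH^{\leq2Kk}(\lambda_0')$ in the class $(1,k)$ has Euler characteristic
\[
\pm\Big(L(\phi)+\frac{L(\phi^k)-L(\phi)}{k}\Big),
\]
and it injects into $CH^{\leq S}(\lambda_0')$. By \eqref{lef}, $\rk(2Kk)\geq\mu^k/k-O(1)$. Hence $\Gamma(\lambda_0)\geq(\log\mu)/(2K)>0$, and Theorem~\ref{T2}(a) finishes the proof. \qed

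\section{Concluding remarks}\label{S7}

Theorem~\ref{T2} falls short of \cite{A} in one respect, the regularity of the contact form. Suppose that $\lambda=f\lambda_0$ is only of class $C^{k+1}$, and approximate it in $C^{k+1}$ by smooth forms. The proof of Lemma~\ref{Lcover}, with $k$ fixed, bounds the upper limit of their entropies by $\htop(\lambda)+C/k$. Here $C$ depends only on $M$ and the $C^1$ norm of $R_\lambda$. Theorem~\ref{T2} then gives
\[
\htop(\lambda)\geq\frac{\Gamma}{\max f}-\frac Ck .
\]
We can neither remove the error term nor show that it is needed. The problem is an analogue of Shub's entropy conjecture in finite smoothness.

\medskip
\textbf{Question 1.} Does $\htop(\lambda)\geq\Gamma/\max f$ hold for all contact forms of class $C^2$?

\medskip
For an overtwisted contact structure there are no augmentations, so only the first assertion of Theorem~\ref{T2} applies. Nevertheless, by Theorem~\ref{T3} and \cite[Corollary 5]{CE}, $\hbar$ is positive for every contact form on a closed $3$-manifold which is not a graph manifold.

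\medskip
\textbf{Question 2.} Is there an overtwisted contact manifold of dimension at least five on which $\hbar(\lambda)>0$ for every contact form $\lambda$?

\end{document}
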